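\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{The limit shape of the geodesic watermelon in the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the directed landscape, we consider the $k$ disjoint paths of largest total weight between two fixed points. We show that, after division by $k^{1/3}$, they converge uniformly to a deterministic shape. The outermost paths trace a cycloid, and at each time the density of paths is a parabola. The main step is a sharp bound on the cost of disjointness: paths of density $\rho$ pay at least $\rho^2/2$ per unit area. The constant $1/2$ comes from the waiting times in the stationary melonization of Brownian motions, the sorting procedure behind Busani's construction of the stationary horizon.
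\end{abstract}

\tableofcontents

\section{Introduction}

In \emph{last passage percolation} (LPP), a directed path collects random weights, and a heaviest path between two points is called a geodesic. One can also ask for the heaviest family of $k$ disjoint paths between the two points. This family is the \emph{geodesic watermelon}. Its weight is well understood in solvable models. By Greene's theorem it is the sum of the top $k$ lines obtained by sorting the environment, and these lines are distributed as eigenvalues of random matrices \cite{Bar01,OY02,BBO05}.

Much less is known about the location of the paths. Basu, Ganguly, Hammond and Hegde \cite{BGHH22} proved that, in a square of side $n$, the watermelon has width of order $k^{1/3}n^{2/3}$. Dauvergne and Zhang \cite{DZ24} constructed the watermelon in the \emph{directed landscape}, the scaling limit of LPP found in \cite{DOV22}, and its limit shape as $k\to\infty$ is among the open questions of their paper. Later work on disjoint paths in the landscape includes \cite{DV24,DP26}. To our knowledge, even the existence of a limit shape has remained open.

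Without disorder such questions are classical. Limit shapes of non-intersecting paths minimize an explicit action \cite{CKP01}. For Brownian paths of density $\rho$ the interaction term is a multiple of $\rho^3$ \cite{Mat94}, the boundary of the watermelon is an ellipse, and the density is a semicircle. In a random environment, replica computations predict an interaction proportional to $\rho^2$ at low density \cite{Kar87,EK01}. The determinantal formulas for the weight do not describe the positions of the paths.

\emph{In this work we prove that the geodesic watermelon in the directed landscape has a limit shape, and we compute it.}

Our starting point is the \emph{stationary melonization} of Busani \cite{Bus24}, which builds on Fan and Sepp\"al\"ainen \cite{FS20}. There, two-sided random walks with distinct drifts are sorted by queues. Each exchange of two lines involves an exponential waiting time whose mean is the inverse of the difference of their drifts. The resulting stationary melon is then controlled by the \emph{packed} melon, in which all lines start together. In \cite{Bus24} this is used to study single geodesics. We let $M$ disjoint paths run through the same construction. If they leave a point with velocities $1,2,\dots,M$, the waiting times add up to about $M\log M$. The density of such a fan decays like the inverse of time, and the coefficient of the logarithm gives the cost of a unit of density.

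\subsection{Notation}
We write $\R^m_\le=\{x\in\R^m:x_1\le\dots\le x_m\}$, $|x|$ for the Euclidean norm, $0^m$ for the zero vector, and $x+c$ for $(x_1+c,\dots,x_m+c)$. We write $[p,q]^m_\le$ for the vectors of $\R^m_\le$ with entries in $[p,q]$. We say that $x'$ is \emph{more spread} than $x$ if $x'_{i+1}-x'_i\ge x_{i+1}-x_i$ for all $i$. The letters $C,c$ denote positive universal constants that may change from line to line, and $Z$ is a standard normal variable.

\subsection{Main results}
Let $\cL(x,s;y,t)$, $s<t$, be the directed landscape. The weight of a continuous path $\gamma:[s,t]\to\R$ is
\[
W(\gamma)=\inf_{s=r_0<\dots<r_n=t}\ \sum_{j=1}^n\cL\big(\gamma(r_{j-1}),r_{j-1};\gamma(r_j),r_j\big).
\]
A tuple of paths $\pi=(\pi_1,\dots,\pi_m)$ is \emph{disjoint} if $\pi_1<\dots<\pi_m$ on $(s,t)$, and its weight is $W(\pi)=\sum_iW(\pi_i)$. For $x,y\in\R^m_\le$, let $\cL(x,s;y,t)$ be the supremum of $W(\pi)$ over disjoint tuples with $\pi(s)=x$ and $\pi(t)=y$. A tuple that attains it is an \emph{optimizer}. The watermelon $\pi^k$ is the almost surely unique optimizer from $(0^k,0)$ to $(0^k,1)$.

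Define the cycloid $\Gamma:[0,1]\to[0,\infty)$ by
\begin{equation}\label{cyc}
t=\frac{\varphi-\sin\varphi}{2\pi},\qquad \Gamma(t)=\varrho\,(1-\cos\varphi),\qquad 0\le\varphi\le2\pi,\qquad \varrho=\Big(\frac{3}{16\pi^2}\Big)^{1/3}.
\end{equation}
Let $Q:[0,1]\to[-1,1]$ be the quantile function of the probability density $\frac34(1-z^2)$ on $[-1,1]$.

\begin{theorem}\label{thm:shape}
As $k\to\infty$,
\[
\max_{1\le i\le k}\ \sup_{0\le t\le1}\ \big|k^{-1/3}\pi^k_i(t)-\Gamma(t)\,Q(i/k)\big|\longrightarrow0\qquad\text{in probability.}
\]
\end{theorem}

In particular the two outermost paths converge to $\pm\Gamma$. For $0<t<1$, the empirical measure of $k^{-1/3}\pi^k(t)$ converges to the density
\[
\frac{3}{4\Gamma(t)}\Big(1-\frac{x^2}{\Gamma(t)^2}\Big)^+ .
\]
The largest half-width is $\Gamma(1/2)=(3/(2\pi^2))^{1/3}$, and $\Gamma(t)\sim\frac32t^{2/3}$ as $t\to0$.

The second result bounds the weight of $m$ paths whose endpoints lie in an interval of length $w$. With $\rho=m/w$, the quantity $m^2t/w$ below is $\rho^2$ times the area $wt$.

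\begin{theorem}\label{thm:press}
For every $\epsilon\in(0,1/2)$ there exist $\delta(\epsilon)>0$ and $m_0$ with the following property. If $m\ge m_0$ and $w,t>0$ satisfy $m^{-1/4}\le t\sqrt{m/w^3}\le\delta(\epsilon)$, then for all $x,y\in[0,w]^m_\le$,
\[
\E\,\cL(x,0;y,t)\le-\Big(\frac12-\epsilon\Big)\frac{m^2t}{w}.
\]
\end{theorem}

\begin{remark}
The constant $1/2$ cannot be increased; see Remark \ref{rem:sharp}.
\end{remark}

\begin{remark}
The proof uses the exact shear and scale invariance of the landscape. We do not treat lattice models with $k$ growing with $n$, or the fluctuations around the limit shape.
\end{remark}

We close the introduction with an outline. Describe the watermelon by the position $X(u,t)$ at time $t$ of the path with label $uk$, in units of $k^{1/3}$. The proof has three parts.
\begin{enumerate}
\item The stationary melon bounds the weight of a fan of disjoint paths from above (Section \ref{sec:q}).
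\item A fan can be assembled from rescaled copies of any one block of paths. No block can therefore be too heavy, which is Theorem \ref{thm:press} (Section \ref{sec:ext}).
\item It follows that the weight of the watermelon is at most $-k^{5/3}$ times the action $\iint(\partial_tX)^2+\frac1{2\partial_uX}$. The minimum of this action equals the known asymptotic cost of the watermelon, so $X$ must be the minimizer (Section \ref{sec:conv}).
\end{enumerate}

\section{Disjoint paths through stationary queues}\label{sec:q}

The goal of this section is Proposition \ref{prop:fan}, an upper bound on the weight of a fan in Brownian LPP.

\subsection{Preliminaries on Brownian queues}
Let $f,g:\R\to\R$ be continuous, and suppose that $h=f-g$ tends to $-\infty$ at $-\infty$. Put
\begin{equation}\label{queue}
\mu(t)=\sup_{s\le t}h(s),\qquad J=\mu-h,\qquad D=f+J=g+\mu,\qquad R=g-J=f-\mu .
\end{equation}
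The function $J$ is the \emph{waiting time}. It depends only on the increments of $f$ and $g$. We use the Brownian form of Burke's theorem.

\begin{lemma}[\cite{OY01}]\label{lem:burke}
Suppose that the increments of $f$ and $g$ are those of independent two-sided standard Brownian motions with drifts $\lambda>0$ and $0$. Then the same holds for $D$ and $R$, and each $J(t)$ is exponential with mean $1/\lambda$.
\end{lemma}

\subsection{Melonization and disjoint paths}
A \emph{stack} is a finite list of continuous functions on $\R$, called lines, ordered from bottom to top. A path moves up the stack, and is given by the non-decreasing sequence of times at which it passes from one line to the next. It collects the increment of each line between the time it enters and the time it leaves. Paths $1,\dots,M$ are disjoint if, on each line visited by path $i$, this path leaves no later than path $i+1$ enters.

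Let $B$ be a stack of $n\ge M$ independent two-sided standard Brownian motions. For $\xi,\xi'\in\R^M_\le$, let $B[\xi\to\xi']$ be the largest total weight of disjoint paths such that path $i$ enters the bottom line at time $\xi_i$ and leaves the top line at time $\xi'_i$.

We also need paths that come from $-\infty$. Mark $M$ lines of a stack, and let path $i$ start on the $i$th marked line from the top. If this line is $f$ and the path leaves it at time $z\in\R$, the path collects $f(z)$ from it. Fix $T\in\R$, and let $H$ be the supremum of the total weight of $M$ such disjoint paths that all leave the top line at time $T$.

\begin{lemma}\label{lem:swap}
Suppose that a marked line $f$ lies directly below an unmarked line $g$, and that $f-g\to-\infty$ at $-\infty$. Replace them by the unmarked line $R$ below and the marked line $D$ above. Then $H$ does not change.
\end{lemma}

\begin{proof}
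For $p\le q$ we have
\begin{equation}\label{maxid}
\max_{[p,q]}(h-2\mu)=\max_{[p,q]}h-\mu(p)-\mu(q).
\end{equation}
This is clear if $\mu(p)=\mu(q)$. Otherwise $\max_{[p,q]}h=\mu(q)$. Moreover $h-2\mu\le-\mu(p)$ on $[p,q]$, with equality at the first time in $[p,q]$ at which $h=\mu(p)$.

Let path $i$ be the one that starts on $f$. Paths $j<i$ do not visit the two lines. Fix all passage times except those from the lower of the two lines to the upper one. For $j>i$ let $a_j$ be the time at which path $j$ enters the lower line, and for $j\ge i$ let $b_j$ be the time at which it leaves the upper line. Put
\[
p_j=a_j\vee b_{j-1}\quad(j>i),\qquad q_j=b_j\wedge a_{j+1}\quad(j\ge i),\qquad a_{M+1}=\infty .
\]
In both stacks, the only constraint on the remaining passage time of a path $j>i$ is that it lie in $[p_j,q_j]$. In the old stack, path $i$ may leave $f$ at any time up to $q_i$. The largest weight collected from the two old lines is therefore
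\[
\mu(q_i)+g(b_i)+\sum_{j>i}\Big(\max_{[p_j,q_j]}h-f(a_j)+g(b_j)\Big).
\]
Since $R-D=h-2\mu$, the largest weight collected from the two new lines is
\[
D(b_i)+\sum_{j>i}\Big(\max_{[p_j,q_j]}(h-2\mu)-R(a_j)+D(b_j)\Big).
\]
By \eqref{queue} and \eqref{maxid}, the second expression minus the first is
\[
\mu(b_i)-\mu(q_i)+\sum_{j>i}\big(\mu(a_j)+\mu(b_j)-\mu(p_j)-\mu(q_j)\big).
\]
This vanishes, because $\{q_j,p_{j+1}\}=\{b_j,a_{j+1}\}$ for $i\le j<M$ and $q_M=b_M$.
\end{proof}

\begin{lemma}\label{lem:stat}
Let $\lambda_1,\dots,\lambda_M>0$ and $\xi_1<\dots<\xi_M\le T$. Put $G_1=0$. For $i\ge2$, let $G_i$ be the mean last passage value of one path, over a time interval of length $\xi_i-\xi_{i-1}$, through independent standard Brownian motions with drifts $\lambda_j-\lambda_i$, $j=i,i-1,\dots,1$, from bottom to top. Then
\[
\E\,B[\xi\to(T,\dots,T)]\le\sum_{i=1}^M\Big(\lambda_i(T-\xi_i)+\frac n{\lambda_i}-G_i\Big).
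\]
\end{lemma}

\begin{proof}
Below $B$ place marked lines $f_1,\dots,f_M$, with $f_1$ on top. Here $f_i$ is a two-sided Brownian motion with drift $\lambda_i$ and $f_i(0)=0$, and all lines are independent.

Move the $n$ unmarked lines to the bottom by $nM$ applications of Lemma \ref{lem:swap}. By Lemma \ref{lem:burke}, after each exchange the lines still have independent Brownian increments, with drift $\lambda_i$ on the $i$th marked line and drift $0$ on the unmarked lines. Each exchange adds a waiting time of mean $1/\lambda_i$ to the marked line involved. In the final stack the marked lines are the top $M$ lines. No path can leave its line before time $T$, so $H$ is the sum of their values at $T$. Hence
\begin{equation}\label{EH}
\E H=\sum_i\big(\lambda_iT+n/\lambda_i\big).
\end{equation}

In the original stack we bound $H$ from below by a choice of paths. Path $1$ stays on $f_1$ until time $\xi_1$. For $i\ge2$, path $i$ stays on $f_i$ until time $\xi_{i-1}$, and then crosses $f_i,\dots,f_1$ optimally during $[\xi_{i-1},\xi_i]$. These paths are disjoint, and path $i$ has collected a weight of mean $\lambda_i\xi_i+G_i$ when it enters $B$. The paths then cross $B$ optimally. Comparison with \eqref{EH} gives the claim.
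\end{proof}

\subsection{The weight of a fan}
For $x,y\in\R^M_\le$ and large $n$, define
\begin{equation}\label{Ln}
\cL_n(x,y)=n^{-1/3}\Big(B\big[2n^{2/3}x\to n+2n^{2/3}y\big]-2Mn-2n^{2/3}\sum_i(y_i-x_i)\Big).
\end{equation}

\begin{proposition}\label{prop:fan}
For each $\kappa\in(0,1)$ there is an integer $b$ with the following property. Let $\gamma,d>0$ and $r\ge\max\{b,1/(d^2\gamma)\}$. Suppose that $x\in\R^M$ satisfies $x_i-x_{i-1}\ge\gamma$ for all $i$, and $x_i-x_j\le d(i-j)$ whenever $i-j\ge r$. Then
\[
\limsup_{n\to\infty}\E\,\cL_n(x,0^M)\le-|x|^2-(1-\kappa)\frac Md\log\frac M{9r}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:stat} with $T=n$, $\xi=2n^{2/3}x$ and $\lambda_i=1+x_in^{-1/3}$. We have
\[
\lambda_i(n-\xi_i)+n/\lambda_i=2n-2n^{2/3}x_i-n^{1/3}x_i^2+O(1).
\]
By Brownian scaling $G_i=n^{1/3}g_i$, where $g_i$ is the mean last passage value, over time $x_i-x_{i-1}$, through Brownian motions with variance $2$ per unit time and drifts $-2(x_i-x_j)$, $j=i,\dots,1$. Thus the upper limit is at most $-|x|^2-\sum_ig_i$.

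The mean last passage value through $b$ driftless lines of variance $2$ over time $u$ is $(1+o(1))\,2\sqrt{2bu}$ as $b\to\infty$, with an error independent of $u$ \cite{Bar01}. Fix $b$ so that it is at least $(1-\kappa/2)\,2\sqrt{2bu}$.

Let $\ell_0=\lceil r/b\rceil$. For $\ell_0<\ell\le(i-1)/b$, call the lines $j$ with $(\ell-1)b<i-j\le\ell b$ block $\ell$. Their drifts are at least $-2d\ell b$. Let the path spend time $u_\ell=1/(2d^2\ell^2b)$ crossing block $\ell$ optimally. It spends the remaining time on line $i$, which has drift $0$, and passes all other lines instantly. This is possible because
\[
\sum_{\ell>\ell_0}u_\ell\le\frac1{2d^2b\ell_0}\le\gamma .
\]
The mean weight collected in block $\ell$ is at least
\[
(1-\kappa/2)\,2\sqrt{2bu_\ell}-2d\ell b\,u_\ell=\frac{1-\kappa}{d\ell}.
\]
Since $b(\ell_0+1)\le3r$, we obtain $g_i\ge\frac{1-\kappa}d\log\frac i{3r}$. This also holds when there are no blocks, since the logarithm is then non-positive. Sum over $i$ and use $M!\ge(M/3)^M$.
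\end{proof}

\subsubsection*{Relevant literature}
The maps $D$ and $R$ are the Brownian versions of the sorting operations in \cite{FS20,Bus24}. Of the results on waiting times in those papers we need only the exponential law, and not the joint independence. The invariance of multi-path weights under sorting is known from \cite{NY04,BBO05,DOV22}. Dauvergne and Vir\'ag \cite{DV24} developed it for two-sided lines and used it to construct multi-path Busemann functions, and Barraquand and Le Doussal \cite{BLD23} studied a stationary model of disjoint polymers. Lemma \ref{lem:swap} is a case of this invariance. We included its proof to fix the conventions at $-\infty$.

\section{The extended landscape}\label{sec:ext}

We first recall the known properties of multi-path weights. We then compare general endpoints with packed ones, and prove Theorem \ref{thm:press}.

\subsection{Definition and main properties}
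The following facts about single paths are from \cite{DOV22,DV21}, and those about tuples are from \cite{DZ24}.

\begin{theorem}\label{thm:known}
The following hold.
\begin{enumerate}
\item\label{k1} For each $m$, $\cL(x,s;y,t)$ is continuous in its arguments, and $\cL(x,r;z,t)\ge\cL(x,r;y,s)+\cL(y,s;z,t)$ for $r<s<t$. The restrictions of $\cL$ to time intervals with disjoint interiors are independent.
\item\label{k2} Almost surely, optimizers exist for all endpoints. For fixed endpoints the optimizer is almost surely unique.
\item\label{k3} The law of the landscape is invariant under translations and reflections of space and time. For $q>0$ and $v\in\R$, it is also the law of
\[
q^{-1/2}\cL(qx,q^{3/2}s;qy,q^{3/2}t)\quad\text{and of}\quad\cL(x+vs,s;y+vt,t)+2v(y-x)+v^2(t-s).
\]
\item\label{k4} For real $x\le x'$ and $y\le y'$,
\[
\cL(x,s;y,t)+\cL(x',s;y',t)\ge\cL(x,s;y',t)+\cL(x',s;y,t).
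\]
\item\label{k5} There is a random $K$ with $\P(K>r)\le Ce^{-cr^{3/2}}$ such that, for all real $x,y$ and $0\le s<t\le1$,
\[
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le K\log^2(2+|x|+|y|).
\]
\item\label{k6} For fixed $x,y\in\R^m_\le$, $\cL_n(x,y)$ converges in distribution to $\cL(x,0;y,1)$.
\item\label{k7} We have $\cL(0^m,0;0^m,1)=\mathfrak a_1+\dots+\mathfrak a_m$ for all $m$, where $\mathfrak a_1>\mathfrak a_2>\cdots$ is the Airy point process.
\end{enumerate}
\end{theorem}

The symmetries in item \ref{k3} pass to tuples and take optimizers to optimizers. For $x,y\in\R^m_\le$ put
\[
\Lambda(x,y;t)=\cL(x,0;y,t)+\frac{|x-y|^2}t,\qquad F(x,y;t)=\E\,\Lambda(x,y;t).
\]
The law of $\Lambda(x,y;t)$ is unchanged if we add a constant to $x$ or to $y$, or exchange $x$ and $y$. Also $\Lambda(qx,qy;q^{3/2}t)$ has the law of $q^{1/2}\Lambda(x,y;t)$. Dropping the disjointness constraint gives $\Lambda(x,y;t)\le\sum_i\Lambda(x_i,y_i;t)$, and each summand has the law of $t^{1/3}\mathfrak a_1$. Hence
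\begin{equation}\label{plus}
\|\Lambda(x,y;t)^+\|_2\le Cm\,t^{1/3}.
\end{equation}

\subsection{Comparison with the packed melon}
We begin with the usual path-switching argument. Maxima and minima of tuples are taken coordinatewise and pointwise in time.

\begin{lemma}\label{lem:switch}
Let $\pi,\sigma$ be disjoint $m$-tuples of finite weight on the same time interval. Then $\pi\vee\sigma$ and $\pi\wedge\sigma$ are disjoint, and
\[
W(\pi\vee\sigma)+W(\pi\wedge\sigma)\ge W(\pi)+W(\sigma).
\]
Suppose also that $\sigma$ is the unique optimizer between its endpoints, that $\pi\le\sigma$ at the initial and final times, and that $W(\pi\wedge\sigma)\le W(\pi)$. Then $\pi\le\sigma$ at all times.
\end{lemma}

\begin{proof}
Disjointness is immediate. For a fixed partition of time, item \ref{k4} of Theorem \ref{thm:known} shows that the sums defining the two weights on the left add up to at least $W(\pi)+W(\sigma)$. The sums decrease under refinement, so we may take the infimum for all paths at once. Under the additional assumptions, $\pi\vee\sigma$ has the endpoints of $\sigma$ and weight at least $W(\sigma)$. It therefore equals $\sigma$.
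\end{proof}

\begin{lemma}\label{lem:width}
There is a constant $C_0$ such that, for $x,y\in[p,q]^m_\le$, the optimizer from $(x,0)$ to $(y,t)$ stays within distance $C_0m^{1/3}t^{2/3}$ of $[p,q]$ with probability at least $1-Ce^{-c\sqrt m}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:switch} and its mirror image, the optimizer lies between the packed optimizers with all endpoints at $p$ and with all endpoints at $q$. By symmetry and scaling it is enough to treat $\pi^m$.

Removing one path from $\pi^m$ leaves a disjoint $(m-1)$-tuple, so $W(\pi^m_i)\ge\mathfrak a_m$ for every $i$. If $\pi^m_i(r)=z$ for some $0<r<1$, then item \ref{k5} gives
\[
\mathfrak a_m\le-4z^2+2K\log^2(2+|z|).
\]
By Lemma \ref{lem:airy}, with the stated probability we have $\mathfrak a_m\ge-Cm^{2/3}$ and $K\le m^{1/3}$. On this event $|z|\le C_0m^{1/3}$.
\end{proof}

The next lemma says that the packed configuration is the most costly one.

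\begin{lemma}\label{lem:spread}
The variable $\Lambda(x,y;t)$ is integrable. If $x'$ is more spread than $x$ and $y'$ is more spread than $y$, then $F(x',y';t)\ge F(x,y;t)$. In particular, for all $x,y\in\R^m_\le$,
\begin{equation}\label{minus}
\E\,\Lambda(x,y;t)^-\le Cm^{5/3}t^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being clear. Let $I=\{j,\dots,m\}$ with $j\ge2$, and let $y'$ be obtained by adding $c>0$ to the coordinates of $y$ in $I$. Let $\pi$ be the optimizer from $x$ to $y$, and $\sigma$ the optimizer from $x_I$ to $y_I+c$.

The tuple $(\pi_1,\dots,\pi_{j-1},\pi_I\vee\sigma)$ is disjoint and goes from $x$ to $y'$. The tuple $\pi_I\wedge\sigma$ goes from $x_I$ to $y_I$. The quadratic terms on the two sides agree, so Lemma \ref{lem:switch} gives
\[
\Lambda(x,y';t)\ge\Lambda(x,y;t)+\Lambda(x_I,y_I+c;t)-\Lambda(x_I,y_I;t).
\]
The last two variables have the same law, and are integrable by induction. Together with \eqref{plus}, this shows that such a move preserves integrability and does not decrease $F$. The same is true for moves of $x$.

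Any more spread pair is reached by finitely many of these moves and translations. Every pair is more spread than $(0^m,0^m)$, and $F(0^m,0^m;t)\ge-Cm^{5/3}t^{1/3}$ by Lemma \ref{lem:airy}. Now \eqref{minus} follows from \eqref{plus}.
\end{proof}

\begin{lemma}\label{lem:conc}
Uniformly in $x,y\in\R^m_\le$ and $t>0$,
\[
\|\Lambda(x,y;t)\|_2\le Cm^{5/3}t^{1/3},\qquad\E\big|\Lambda(x,y;t)-F(x,y;t)\big|=o(m^{5/3})\,t^{1/3}\quad\text{as }m\to\infty.
\]
Moreover $\E\,\cL(x,0;y,1)\le\liminf_n\E\,\cL_n(x,y)$.
\end{lemma}

\begin{proof}
Take $t=1$. The variable $\cL_n(x,y)$ is the supremum of a Gaussian process. By item \ref{k6} and Lemma \ref{lem:ehr}, the last assertion holds, and $\Lambda$ has the law of $\psi(Z)$ with $\psi$ convex and non-decreasing.

By \eqref{plus} and \eqref{minus} we have $\psi(0)\ge-Cm^{5/3}$ and $\psi(1)\le Cm$. Convexity gives $\psi(z)\ge-Cm^{5/3}(1+|z|)$. Together with \eqref{plus}, this proves the $L^2$ bound.

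For large $m$, define $z_m\ge1$ by $\P(Z>z_m)=m^{-1/3}$. Then $\psi(z_m)\le Cm^{4/3}$ by \eqref{plus}. By convexity,
\[
|\psi(z)-\psi(0)|\le|z|\,\frac{\psi(z_m)-\psi(0)}{z_m}\le\frac{Cm^{5/3}|z|}{z_m}\qquad\text{for }z\le z_m .
\]
The event $\{Z>z_m\}$ contributes at most $\E\Lambda^++Cm^{5/3}m^{-1/3}$ to $\E|\psi(Z)-\psi(0)|$. Since $z_m\to\infty$, the proof is complete.
\end{proof}

\subsection{Upper bound on the weight of a block}

\begin{proof}[Proof of Theorem \ref{thm:press}]
By scaling we take $w=1$, so that $m^{-3/4}\le t\le\delta m^{-1/2}$. Choose $\kappa\in(0,1)$ and an integer $A>5$ such that
\begin{equation}\label{choice}
\frac{(1-\kappa)(1-5/A)}{1+3\kappa}\ge1-\epsilon .
\end{equation}
Choose $\delta\le1$ with $C_0\delta^{2/3}<\kappa/2$. Put $N=m^{A-1}$ and $M=Nm=m^A$. Let $\zeta^x\in\R^M_\le$ consist of the $N$ translates $x+a(1+\kappa)$, $0\le a<N$, and define $\zeta^y$ in the same way. All error terms below are uniform in $x,y,t$ as $m\to\infty$.

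\medskip\noindent\textbf{The plan.} We place $N$ copies of the block side by side, with gaps wide enough that they do not interact. We then stack dilated copies of this row to form a fan. By scale invariance, each dyadic interval of time contributes the same amount to the weight of the fan. There are enough such intervals to make the errors at the two ends negligible, and Proposition \ref{prop:fan} bounds the total.

\medskip\noindent\emph{A row of blocks.} By Lemma \ref{lem:width}, outside an event of probability $CNe^{-c\sqrt m}$, the optimizers of the $N$ translated blocks stay in disjoint vertical strips. Their union is then a disjoint tuple. On the exceptional event we use the Cauchy--Schwarz inequality and the $L^2$ bound of Lemma \ref{lem:conc}. Since $M$ is a fixed power of $m$, for large $m$ this gives
\begin{equation}\label{row}
F(\zeta^x,\zeta^y;t)\ge NF(x,y;t)-1 .
\end{equation}

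\medskip\noindent\emph{Stacking the rows.} Define $1=s_0>s_1>\cdots$ by
\[
\Delta_j:=s_j-s_{j+1}=t\,s_{j+1}^{3/2},
\]
and let $j_*$ be the first index with $s_{j_*}\le M^{-2}$. Let $\zeta_j=\zeta^x$ for even $j$ and $\zeta_j=\zeta^y$ for odd $j$, and put $z_j=s_j\zeta_j$. We require the $M$ paths from $(0^M,0)$ to pass through $z_j$ at time $s_j$. Expanding the square gives
\[
\frac{|z_j-z_{j+1}|^2}{\Delta_j}=s_j|\zeta_j|^2-s_{j+1}|\zeta_{j+1}|^2+\frac{s_js_{j+1}}{\Delta_j}\,N|x-y|^2 .
\]
The first two terms telescope. By item \ref{k1} of Theorem \ref{thm:known},
\begin{equation}\label{stack}
F(0^M,\zeta^x;1)\ge F(0^M,z_{j_*};s_{j_*})+\sum_{j<j_*}\Big(F(z_{j+1},z_j;\Delta_j)-\frac{s_js_{j+1}}{\Delta_j}N|x-y|^2\Big).
\end{equation}
The first term on the right is at least $-CM^{5/3}s_{j_*}^{1/3}\ge-CM$.

The vector $z_j$ is more spread than $s_{j+1}\zeta_j$. Lemma \ref{lem:spread} and scaling give
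\[
F(z_{j+1},z_j;\Delta_j)\ge s_{j+1}^{1/2}F(\zeta^x,\zeta^y;t).
\]
We also have $s_js_{j+1}/\Delta_j\le s_{j+1}^{1/2}(1+t)/t$ and $|x-y|^2\le m$. By \eqref{row}, the $j$th summand in \eqref{stack} is therefore at least $s_{j+1}^{1/2}N\big(\E\cL(x,0;y,t)-m-1\big)$. Finally,
\[
t\sum_{j<j_*}s_{j+1}^{1/2}=\sum_{j<j_*}\Big(\frac{s_j}{s_{j+1}}-1\Big)=(1+O(t))\log\frac1{s_{j_*}}=(2+o(1))\log M .
\]
We conclude that
\begin{equation}\label{lower}
F(0^M,\zeta^x;1)\ge-CM+(2+o(1))\frac{N\log M}t\big(\E\cL(x,0;y,t)-m-1\big).
\end{equation}

\medskip\noindent\emph{The bound from the queues.} Let $z'_i=\zeta^x_i+\kappa i/m$. This vector is more spread than $\zeta^x$, its gaps are at least $\gamma=\kappa/m$, and
\[
z'_i-z'_j\le(1+2\kappa)\frac{i-j}m+3\qquad\text{for }i>j .
\]
For large $m$ it satisfies the assumptions of Proposition \ref{prop:fan} with $d=(1+3\kappa)/m$ and $r=m^4$. By that proposition, Lemmas \ref{lem:spread} and \ref{lem:conc}, and \eqref{choice},
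\begin{equation}\label{upper}
F(0^M,\zeta^x;1)\le F(z',0^M;1)\le-\frac{1-\kappa}{1+3\kappa}\,Mm\log\frac M{9m^4}\le-(1-\epsilon)Mm\log M .
\end{equation}
Comparing \eqref{lower} and \eqref{upper}, and recalling that $M=Nm$, we get
\[
\E\cL(x,0;y,t)\le m+1-\Big(\frac{1-\epsilon}2-o(1)\Big)m^2t .
\]
Since $m^2t\ge m^{5/4}$, the theorem follows.
\end{proof}

\section{Convergence to the cycloid}\label{sec:conv}

From now on we measure space in units of $k^{1/3}$ and weight in units of $k^{5/3}$. Put
\[
\ell_k(x,s;y,t)=k^{-5/3}\cL(k^{1/3}x,s;k^{1/3}y,t),\qquad X_k(u,t)=k^{-1/3}\pi^k_{\lceil uk\rceil}(t),\quad 0<u\le1 .
\]
By item \ref{k7} of Theorem \ref{thm:known} and Lemma \ref{lem:airy}, almost surely
\begin{equation}\label{total}
k^{-5/3}W(\pi^k)\longrightarrow-A_*,\qquad A_*=\frac35\Big(\frac{3\pi}2\Big)^{2/3}=\frac9{20\varrho}.
\end{equation}

\subsection{Uniformity in the endpoints}
The positions of the watermelon are random, so we need Theorem \ref{thm:press} for all endpoints at once.

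\begin{lemma}\label{lem:unif}
Fix $\epsilon\in(0,1/4)$, real numbers $s,p,v$, and $w,t>0$ with $t\le\frac12\delta(\epsilon)w^{3/2}$. Let $m=m(k)\le k$ satisfy $m/k\to\alpha>0$. With probability tending to one, for all $x\in[p,p+w]^m_\le$ and $y\in[p+vt,p+vt+w]^m_\le$,
\[
\ell_k(x,s;y,s+t)\le-\frac{2v}k\sum_i(y_i-x_i)+\frac mkv^2t-\Big(\frac12-2\epsilon\Big)\frac{\alpha^2t}w .
\]
\end{lemma}

\begin{proof}
By translation and shear invariance we may take $s=p=v=0$. Let $E_k$ be the event that the bound fails. It depends only on the landscape in the time interval $[0,t]$. Fix a small $\sigma\in(0,t/2)$.

Consider the vectors in $[0,w]^m_\le$ that take values in $(w/n)\mathbb Z$ and are constant on consecutive blocks of $\lceil m/n\rceil$ indices. There are at most $(n+1)^n$ of them. For $m\ge n$, each $x\in[0,w]^m_\le$ is within squared distance $3mw^2/n$ of one of them. Taking $n$ large, we obtain a set $\mathcal N_k$, of size bounded in $k$, such that each $x$ has an approximation $x^\circ\in\mathcal N_k$ with $|x-x^\circ|^2\le\sigma^2k$.

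On $E_k$, use continuity to choose a violating pair $(x,y)$ measurably from a countable dense set. Condition on the landscape in $[0,t]$. By independence, \eqref{minus} and Markov's inequality, with conditional probability at least $1/2$ both $\ell_k(x^\circ,-\sigma;x,0)$ and $\ell_k(y,t;y^\circ,t+\sigma)$ are at least $-\sigma-C\sigma^{1/3}$. Thus, if $\sigma$ is small enough, with probability at least $\P(E_k)/2$ there are $x^\circ,y^\circ\in\mathcal N_k$ such that
\[
\ell_k(x^\circ,-\sigma;y^\circ,t+\sigma)\ge-\Big(\frac12-\frac{3\epsilon}2\Big)\frac{\alpha^2t}w .
\]
By Theorem \ref{thm:press}, applied with width $k^{1/3}w$ and time $t+2\sigma$, the left side has mean at most $-(\frac12-\epsilon)\alpha^2t/w+o(1)$ for each fixed pair. Lemma \ref{lem:conc} and a union bound over $\mathcal N_k^2$ show that $\P(E_k)\to0$.
\end{proof}

\subsection{Limit points of the watermelon}
We regard $X_k$ as an element of $\mathcal C=C([0,1],L^2(0,1))$, with $t$ as the parameter. It is non-decreasing in $u$ and vanishes at $t=0,1$. By Lemma \ref{lem:width}, almost surely $|X_k|\le C_0$ for all large $k$. Split each path of $\pi^k$ at times $s<t$ and apply item \ref{k5} of Theorem \ref{thm:known}. For large $k$ this gives
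\[
W(\pi^k)\le-\frac{|\pi^k(t)-\pi^k(s)|^2}{t-s}+3kK\log^2(2+2C_0k^{1/3}).
\]
By \eqref{total}, almost surely, for all large $k$ and all $s,t$,
\begin{equation}\label{holder}
\|X_k(\cdot,t)-X_k(\cdot,s)\|_2^2\le(A_*+1)|t-s| .
\end{equation}
The theorems of Helly and Arzel\`a--Ascoli show that $(X_k)$ is almost surely relatively compact in $\mathcal C$.

Consider the countably many instances of Lemma \ref{lem:unif} in which $\epsilon,s,p,v,w,t$ are rational and $m$ is the number of $i$ with $i/k$ in a given rational interval. Call a sequence of values of $k$ \emph{good} if, almost surely, each of these events holds for all large $k$ in the sequence. By the Borel--Cantelli lemma and a diagonal argument, every sequence has a good subsequence.

\begin{proposition}\label{prop:action}
Almost surely, every limit point $X$ of $X_k$ along a given good sequence has a weak derivative $\partial_tX\in L^2([0,1]^2)$ and satisfies
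\begin{equation}\label{action}
\iint\Big((\partial_tX)^2+X\,\partial_uP+\sqrt{2P}\Big)\,du\,dt\le A_*
\end{equation}
for every continuous $P\ge0$ on $[0,1]^2$ such that $\partial_uP$ is continuous and $P(0,t)=P(1,t)=0$.
\end{proposition}

\begin{proof}
Fix a realization and a subsequence along which $X_k\to X$. Let $v(u,t)$ be a polynomial with rational coefficients. For $n\ge3$ put
\[
U_a=\Big[\frac{a-1}n+\frac1{n^2},\frac an-\frac1{n^2}\Big],\qquad V_a=\Big[\frac an-\frac1{n^2},\frac an+\frac1{n^2}\Big]\cap[0,1].
\]
The intervals $U_1,\dots,U_n$ have length $\alpha=n^{-1}-2n^{-2}$. For $0\le a\le n$, let $b_a(t)$ be the average of $X(\cdot,t)$ over $V_a$. It is continuous in $t$, and the corresponding averages of $X_k$ converge to it uniformly. By monotonicity, the values of $X_k(\cdot,t)$ on $U_a$ lie between its averages over $V_{a-1}$ and $V_a$.

Fix $\sigma>0$ and a rational $\epsilon\in(0,1/4)$. For a large integer $S$ put $t_j=j/S$, $v_{aj}=v(a/n,t_j)$ and $P_{aj}=P(a/n,t_j)$. Choose rational $p_{aj},w_{aj}$ with
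\[
b_{a-1}(t_j)-p_{aj}\in[\sigma,2\sigma],\qquad p_{aj}+w_{aj}-b_a(t_j)\in[\sigma,2\sigma].
\]
Take $S$ so large that $1/S\le\frac12\delta(\epsilon)(2\sigma)^{3/2}$, that $\sup|v|/S<\sigma/3$, and that each $b_a$ oscillates by less than $\sigma/3$ on each $[t_j,t_{j+1}]$. For large $k$, the paths with $i/k\in U_a$, restricted to $[t_j,t_{j+1}]$, then have endpoints to which Lemma \ref{lem:unif} applies with parameters $p_{aj},w_{aj},v_{aj}$.

Path weights are additive in time. Each path whose label lies in no $U_a$ has weight at most $\cL(0,0;0,1)$, so these paths contribute at most $O(k)$. Summing the bounds of Lemma \ref{lem:unif} and using \eqref{total}, we obtain
\[
A_*\ge\sum_{a=1}^n\sum_{j=0}^{S-1}\bigg(2v_{aj}\int_{U_a}\big(X(u,t_{j+1})-X(u,t_j)\big)du-\frac{\alpha v_{aj}^2}S+\Big(\frac12-2\epsilon\Big)\frac{\alpha^2}{Sw_{aj}}\bigg).
\]
By the arithmetic-geometric mean inequality,
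\[
\Big(\frac12-2\epsilon\Big)\frac{\alpha^2}{w_{aj}}\ge\alpha\sqrt{2(1-4\epsilon)P_{aj}}-P_{aj}\big(b_a(t_j)-b_{a-1}(t_j)+4\sigma\big).
\]
Sum the first term by parts in $j$, using that $X$ vanishes at $t=0,1$. Let $S\to\infty$, and then $\sigma,\epsilon\to0$. With $v_a=v(a/n,\cdot)$ and $P_a=P(a/n,\cdot)$, this gives
\[
A_*\ge\sum_{a=1}^n\int_0^1\bigg(-2v_a'\int_{U_a}X\,du-\alpha v_a^2+\alpha\sqrt{2P_a}-P_a(b_a-b_{a-1})\bigg)dt .
\]
Since $P_0=P_n=0$, we have
\[
-\sum_{a=1}^nP_a(b_a-b_{a-1})=\sum_{a=0}^{n-1}b_a(P_{a+1}-P_a).
\]
As $n\to\infty$, $b_{\lfloor un\rfloor}(t)\to X(u,t)$ at every continuity point $u$ of the bounded monotone function $X(\cdot,t)$. Hence
\[
A_*\ge\iint\Big(-2X\,\partial_tv-v^2+X\,\partial_uP+\sqrt{2P}\Big)du\,dt .
\]
By approximation this holds for all $v\in C^1([0,1]^2)$. Taking $P=0$ shows that $\partial_tX\in L^2$. The supremum over $v$ then gives \eqref{action}.
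\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Put $X_*(u,t)=\Gamma(t)Q(u)$.

\medskip\noindent\emph{The bulk.} Let $X$ be as in Proposition \ref{prop:action}. Put
\[
\rho(u)=\frac34\big(1-Q(u)^2\big),\qquad P_*(u,t)=\frac{\rho(u)^2}{2\Gamma(t)^2}.
\]
By Lemma \ref{lem:comp}, $\partial_uP_*=2\Gamma''Q$. We apply \eqref{action} to $\chi(t)P_*$, where the continuous cutoff $\chi$ has compact support in $(0,1)$ and increases to $1$.

Near $t=0$, the functions $\Gamma,\Gamma',\Gamma''$ are of order $t^{2/3},t^{-1/3},t^{-4/3}$. By \eqref{holder}, $\|X(\cdot,t)\|_2=O(t^{1/2})$. The same bounds hold near $t=1$. We may therefore remove the cutoff by dominated convergence, and integrate by parts in $t$ without boundary terms:
\[
\iint X\,\partial_uP_*=-2\iint\partial_tX\,\partial_tX_* .
\]
Completing the square in \eqref{action}, and using Lemma \ref{lem:comp} and \eqref{total}, we find
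\begin{equation}\label{zero}
\iint(\partial_tX-\partial_tX_*)^2\le A_*-\iint\frac{\rho}{\Gamma}+\iint(\partial_tX_*)^2=\frac9{20\varrho}-\frac3{5\varrho}+\frac3{20\varrho}=0 .
\end{equation}
Both $X$ and $X_*$ vanish at $t=0$, so $X=X_*$. Thus $X_k\to X_*$ in $\mathcal C$ almost surely along every good sequence, and hence in probability. Since $X_k$ is monotone in $u$ and $X_*$ is uniformly continuous, for each $\gamma\in(0,1/2)$ we get
\begin{equation}\label{bulk}
\sup_{\gamma\le u\le1-\gamma}\ \sup_{0\le t\le1}|X_k(u,t)-X_*(u,t)|\longrightarrow0\qquad\text{in probability.}
\end{equation}

\medskip\noindent\emph{The edge.} By \eqref{bulk}, monotonicity and reflection symmetry, it remains to prove that for each $\epsilon>0$, with probability tending to one,
\begin{equation}\label{edge}
k^{-1/3}\pi^k_k\le\Gamma+3\epsilon\quad\text{on }[0,1].
\end{equation}
The function $\Gamma$ is concave and continuous. There are therefore finitely many affine functions $h\ge\Gamma$ whose minimum is at most $\Gamma+\epsilon$. Fix one of them. Take $\gamma\in(0,1/2)$ with $2C_0\gamma^{1/3}<\epsilon$, and let $m=\lfloor\gamma k\rfloor$.

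Let $\sigma$ be the optimizer of $m$ paths that all start, at time $0$, and end, at time $1$, on the line $t\mapsto k^{1/3}(h(t)+\epsilon)+C_0m^{1/3}$. By Lemma \ref{lem:width}, shear invariance and \eqref{bulk}, with probability tending to one,
\[
\pi^k_{k-m}<k^{1/3}(h+\epsilon)\le\sigma_1\le\sigma_m\le k^{1/3}(h+2\epsilon)\quad\text{on }[0,1].
\]
Let $\pi$ consist of the $m$ rightmost paths of $\pi^k$. On this event, replacing $\pi$ by $\pi\wedge\sigma$ in $\pi^k$ gives a disjoint tuple with the same endpoints. Hence $W(\pi\wedge\sigma)\le W(\pi)$, and Lemma \ref{lem:switch} yields $\pi\le\sigma$. In particular $\pi^k_k\le k^{1/3}(h+2\epsilon)$. Taking the minimum over the finitely many $h$ proves \eqref{edge}.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that Theorem \ref{thm:press} held with a constant $c>1/2$ in place of $1/2$. Then \eqref{action} would hold with $\sqrt{4cP}$ in place of $\sqrt{2P}$, and the right side of \eqref{zero} would be negative, which is impossible. The constant obtained from the waiting times is therefore exactly the one required by the Airy asymptotics \eqref{total}.
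\end{remark}

\appendix
\section{Appendix}

\subsection{Gaussian suprema}
The use of Ehrhard's inequality to control lower deviations by upper ones, as in Lemma \ref{lem:conc}, follows Paouris and Valettas \cite{PV18}.

\begin{lemma}\label{lem:ehr}
Let each $Y_n$ be an almost surely finite supremum of a separable Gaussian process, not necessarily centred. Suppose that $Y_n$ converges in distribution to a finite variable $Y$. Then $Y$ has the law of $\psi(Z)$ for a convex non-decreasing function $\psi$, and $\E Y\le\liminf_n\E Y_n$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the distribution function of $Z$. By Ehrhard's inequality \cite{Ehr83}, $r\mapsto\Phi^{-1}(\P(Y_n\le r))$ is concave. Hence $\psi_n$, the quantile function of $Y_n$ composed with $\Phi$, is convex. The functions $\psi_n$ converge to the corresponding function $\psi$ for $Y$ at its continuity points. It follows that $\psi$ is convex and that the convergence holds everywhere. Finally,
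\[
\psi_n(z)\ge\psi_n(0)-|z|\big(\psi_n(1)-\psi_n(0)\big)\qquad\text{for all }z,
\]
so Fatou's lemma applies to $\psi_n(Z)$.
\end{proof}

\subsection{The Airy point process}

\begin{lemma}\label{lem:airy}
Almost surely $m^{-2/3}\mathfrak a_m\to-(3\pi/2)^{2/3}$. Moreover $\P(\mathfrak a_m<-r)\le e^{-cr^{3/2}}$ for $r\ge Cm^{2/3}$. In particular $\E\,\mathfrak a_m^-\le Cm^{2/3}$.
\end{lemma}

\begin{proof}
The number of points in $[-r,\infty)$ is distributed as a sum of independent Bernoulli variables \cite{HKPV06}. Its mean is $(1+o(1))\frac2{3\pi}r^{3/2}$ as $r\to\infty$ \cite{Sos00}. The claims follow from Chernoff's bound and the Borel--Cantelli lemma.
\end{proof}

\subsection{Computations for the limit shape}

\begin{lemma}\label{lem:comp}
With $\rho=\frac34(1-Q^2)$, we have
\[
\Gamma''=-\frac3{4\Gamma^2},\qquad\int_0^1\frac{dt}\Gamma=\frac1\varrho,\qquad\int_0^1(\Gamma')^2dt=\frac3{4\varrho},
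\]
\[
(\rho^2)'=-3Q,\qquad\int_0^1\rho\,du=\frac35,\qquad\int_0^1Q^2du=\frac15 .
\]
\end{lemma}

\begin{proof}
From \eqref{cyc}, $dt=(1-\cos\varphi)\,d\varphi/2\pi$ and $\Gamma'=2\pi\varrho\sin\varphi/(1-\cos\varphi)$. Hence $\Gamma''=-4\pi^2\varrho^3/\Gamma^2$, $\int dt/\Gamma=1/\varrho$, and
\[
\int_0^1(\Gamma')^2dt=2\pi\varrho^2\int_0^{2\pi}(1+\cos\varphi)\,d\varphi=4\pi^2\varrho^2 .
\]
The first three identities follow from $4\pi^2\varrho^3=3/4$. Next, $Q'=1/\rho$, so $(\rho^2)'=2\rho\cdot(-\frac32QQ')=-3Q$. The substitution $z=Q(u)$ turns the last two integrals into $\frac9{16}\int_{-1}^1(1-z^2)^2dz=\frac35$ and $\frac34\int_{-1}^1z^2(1-z^2)\,dz=\frac15$.
\end{proof}

\end{document}
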